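\documentclass[12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{latexsym,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{prob}{Problem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ext}{\textstyle\bigwedge\nolimits}

\title{Pontryagin classes and the Kodaira problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schreieder and Tasin asked whether a compact K\"ahler manifold can have the oriented homotopy type of a
smooth complex projective variety without being homeomorphic to any such variety. We give simply connected
examples in every complex dimension $n\geq 18$. In the same dimensions we find K\"ahler manifolds that are
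diffeomorphic to projective varieties, but are not deformation equivalent to any.
\end{abstract}

\maketitle

\section{Introduction}

Kodaira~\cite{Kod} proved that every compact K\"ahler surface deforms to a projective one, and the same is now
known for three-folds, see Lin~\cite{Lin}. In 2004 Voisin~\cite{V1} showed that this fails in all dimensions
$\geq 4$: there are compact K\"ahler manifolds that do not have the homotopy type of a projective variety.
Further examples were found by Voisin~\cite{V2} and by Oguiso~\cite{Og}. In these works the obstruction to
projectivity lies in the cohomology ring. This left open whether anything beyond the homotopy type can prevent
a K\"ahler manifold from being homeomorphic to a projective variety. The question was posed by Schreieder and
Tasin at the end of Section~4 of~\cite{ST}: does some K\"ahler manifold have the oriented homotopy type, but not
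the homeomorphism type, of a smooth complex projective variety?

We show that the answer is yes. For every $n\geq 18$ we construct a simply connected compact K\"ahler $n$-fold
that is orientation-preserving homotopy equivalent to a smooth projective variety, and is not homeomorphic to
any smooth projective variety (Theorem~\ref{t:main}). The obstruction is that the first Pontryagin class has to
be a Hodge class. The same construction separates diffeomorphism from deformation. It gives K\"ahler $n$-folds
that are diffeomorphic to projective varieties, although no such diffeomorphism preserves the first Chern
class (Theorem~\ref{t:diff}).

The method comes from Kotschick's work on the topological invariance of Chern numbers~\cite{K08,K12}. He starts
with two algebraic surfaces that are orientation-reversing homeomorphic~\cite{K92}, notes that their products
with $\C P^1$ are diffeomorphic, and carries bundles from one surface to the other, where they are made
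holomorphic again. He uses the reversal of orientation to change the signature. We use it to change Hodge
types: it can turn the real and imaginary parts of a holomorphic two-form into classes of divisors. A vector
bundle ties this change to a similar one on a four-dimensional real torus, where it decides whether the torus
is projective. The cohomology ring of the projectivised bundle allows both Hodge structures. We then pass to
double coverings whose branch class is seen by the first Pontryagin class, but not by the homotopy type, and
this class excludes the projective Hodge structure. To extract Hodge structures from a cohomology ring we use
the techniques of Voisin and Deligne~\cite{V1,V2,V3}.

\section{Preliminary results}

All manifolds are compact and connected. A rational cohomology class is called algebraic if it is a rational
linear combination of classes of subvarieties. Pullbacks of cohomology classes are usually omitted from the
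notation.

\subsection{Complex tori}\label{ss:tori}

Consider the real torus $T=\C^2/\Z[i]^2$. With its standard complex structure $I$ it is an Abelian surface. Let
$$
\alpha=\alpha_1+i\alpha_2=dz_1\wedge dz_2 \ , \qquad
\varphi=\begin{pmatrix}0&-1\\ 1&1+i\end{pmatrix}\in SL_2(\Z[i]) \ .
$$
The real forms $\alpha_1$ and $\alpha_2$ are integral and non-degenerate. Denote the eigenvalues of $\varphi$
by $\lambda^{\pm 1}$, and put $\delta=\lambda/\bar\lambda$. The real numbers $\delta+\delta^{-1}$ and
$|\lambda|^2+|\lambda|^{-2}$ have sum $|1+i|^2=2$ and product $2\,\mathrm{Re}((1+i)^2-2)=-4$. Therefore
\begin{equation}\label{eq:salem}
\delta+\delta^{-1}=1-\sqrt5 \ , \qquad |\lambda|^2+|\lambda|^{-2}=1+\sqrt5 \ .
\end{equation}
In particular $\lambda$ is neither real nor of modulus one, so that $\lambda^{\pm1}$, $\bar\lambda^{\pm1}$ are
four distinct numbers.

Choose $\C$-linear coordinates $w_1$, $w_2$ on $\C^2$ with $\varphi^*w_1=\lambda w_1$ and
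$\varphi^*w_2=\lambda^{-1}w_2$. Let $J$ be the complex structure on $T$ for which $w_1$ and $\bar w_2$ are
holomorphic coordinates. It commutes with $\varphi$, and it induces the orientation opposite to that of $I$.
Since $\alpha$ is a multiple of $dw_1\wedge dw_2$, the classes $\alpha_1$ and $\alpha_2$ have type $(1,1)$ for
$J$. The next lemma is a version of the well known argument with Salem numbers, compare~\cite{McM,Og}.

\begin{lem}\label{l:nonpol}
The Hodge structures on $H^2(T;\Q)$ defined by $J$ and by $-J$ are not polarisable.
\end{lem}
\begin{proof}
The two structures are conjugate, so we only consider $J$. Suppose that $Q$ is a polarisation, and let
$Q_1(a,b)=Q(\varphi^*a,\varphi^*b)-Q(a,b)$. The map $\varphi^*$ acts on the lines $H^{2,0}$ and $H^{0,2}$ by
$\delta$ and $\bar\delta$. As $\delta\bar\delta=1$ and $H^{2,0}$ is $Q$-orthogonal to $H^{2,0}\oplus H^{1,1}$,
the line $H^{2,0}$ lies in the kernel of $Q_1$. This kernel is defined over $\Q$, so it contains an eigenvector
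of $\varphi^*$ for every Galois conjugate of $\delta$. By~\eqref{eq:salem} one of these conjugates is
$t=|\lambda|^{\pm2}$. The corresponding eigenspace is spanned by one of the real $(1,1)$-classes
$\eta=i\,dw_j\wedge d\bar w_j$. But $Q$ is definite on real $(1,1)$-classes, so
$Q_1(\eta,\eta)=(t^2-1)Q(\eta,\eta)\neq0$. This is a contradiction.
\end{proof}

We regard $\alpha_1$ and $\alpha_2$ as forms on $T\times T$ by pulling back from the first factor. We also use
the non-degenerate integral two-forms on $T\times T$ given by
$$
\beta_j\big((s,t),(s',t')\big)=\alpha_1(\varphi^js,t')-\alpha_1(\varphi^js',t) \ , \qquad j=0,1 \ .
$$
They play the role of the two Poincar\'e bundles in~\cite{V2}. Because $\alpha_1(Js,Jt)=\alpha_1(s,t)$ and
$\alpha_1(Is,-It)=\alpha_1(s,t)$, both have type $(1,1)$ for each of the complex structures $J\oplus J$ and
$I\oplus(-I)$.

\begin{lem}\label{l:rigid}
Let $C$ be a constant complex structure on $T\times T$ for which $\alpha_1$, $\alpha_2$, $\beta_0$ and
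$\beta_1$ have type $(1,1)$. Then the first projection is holomorphic for $C$ and one of $\pm J$.
\end{lem}
\begin{proof}
As $C$ preserves $\alpha_1$, it preserves its kernel $0\oplus\C^2$. Let $C_2$ be the restriction of $C$ to this
kernel, and $C_1$ the induced complex structure on the quotient $\C^2$. The invariance of $\beta_1$ and of
$\beta_0$ gives
$$
\alpha_1(\varphi C_1s,C_2t)=\alpha_1(\varphi s,t)=\alpha_1(C_1\varphi s,C_2t) \ .
$$
Thus $C_1$ commutes with $\varphi$. The four eigenvalues of $\varphi$ as a real endomorphism are distinct,
whence $C_1^*w_j=\pm iw_j$ for $j=1,2$. Since $C_1$ preserves $\alpha$, the two signs are opposite.
\end{proof}

\subsection{Kummer manifolds}\label{ss:kummer}

The Kummer manifold of a complex torus $A$ of dimension at least two is obtained by blowing up the two-torsion
points and dividing by $\pm1$. It is simply connected and K\"ahler, and it is projective if $A$ is;
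see~\cite{Sp} and Section~3.2 of~\cite{V1}. Its rational cohomology is the invariant part of the cohomology of
the blowup. So it is generated by the subalgebra $\ext^{\mathrm{ev}}H^1(A;\Q)$, with the Hodge structure coming
from $A$, and by the classes $\Delta_j$ of the exceptional divisors.

We need three Kummer manifolds:
$$
K_0 \ \text{ of } \ (T,I) \ , \qquad K \ \text{ of } \ (T\times T,J\oplus J) \ , \qquad
K' \ \text{ of } \ (T\times T,I\oplus(-I)) \ .
$$
The surface $K_0$ and the four-fold $K'$ are projective. Write $U=H^1(T\times T;\Q)$. In $H^*(K;\Q)$ the
$\Delta_j$ annihilate $\ext^2U$, we have $\Delta_j\Delta_l=0$ for $j\neq l$, and the $\Delta_j^2$ are linearly
independent modulo $\ext^4U$.

The complex structures $J\oplus J$ and $I\oplus(-I)$ induce the same orientation. They can therefore be joined
by a path of constant complex structures, along which the Kummer manifolds form a smooth fibre bundle. We obtain
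an orientation-preserving diffeomorphism
\begin{equation}\label{eq:h}
h\colon K\longrightarrow K'
\end{equation}
that induces the identity on $\ext^{\mathrm{ev}}U$.

\subsection{Complex surfaces}

Kotschick~\cite{K92} used surface geography to find orientation-reversing homeomorphic surfaces. We need such a
pair with some control over the Hodge structures. The proof relies on two results.
\begin{itemize}
\item For every $\tau\in[2,3]$ there are simply connected surfaces of general type with $c_1^2/c_2$ arbitrarily
close to $\tau$ (Roulleau and Urz\'ua~\cite{RU}).
\item The isometry group of a unimodular lattice with $b_+,b_-\geq2$ is transitive on the primitive vectors of
given square and type, the two types being characteristic and non-characteristic (Wall~\cite{W62}).
\end{itemize}

\begin{prop}\label{p:surfaces}
There are simply connected smooth projective surfaces $S$ and $S'$, a surjective morphism
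$q\colon S'\to K_0$, and an isomorphism $g\colon H^2(S';\Z)\to H^2(S;\Z)$ that reverses the sign of the
intersection form, with the following properties. Put $v_j'=q^*\alpha_j$ and $v_j=g(v_j')\in H^2(S;\Q)$. Then
\begin{enumerate}
\item[(i)] $v_1$ and $v_2$ are algebraic, and they span a negative definite plane;
\item[(ii)] $c_1(S)\cdot v_1\neq0$, and $H\cdot v_1\neq0$ for every ample class $H$ on $S$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose simply connected surfaces of general type $P_l$ whose slopes $c_1^2/c_2$ converge to an irrational number
in $(2,3)$. Then $c_2(P_l)\to\infty$. By the signature theorem, $b_-(P_l)\to\infty$ and
$b_+(P_l)/b_-(P_l)$ converges to some $\rho>1$.

Let $L$ be very ample on $K_0\times\C P^N$, and let $Q_d$ be the intersection of $N$ general divisors in $|dL|$.
By the Lefschetz theorem the surface $Q_d$ is simply connected and $H^2(K_0;\Q)$ injects into $H^2(Q_d;\Q)$. In
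particular $\alpha$ pulls back to a non-zero holomorphic two-form, so $Q_d\to K_0$ is surjective. The Chern
numbers $c_1^2(Q_d)$ and $c_2(Q_d)$ are polynomials in $d$, with leading terms $N^2L^{N+2}d^{N+2}$ and
$\binom{N+1}{2}L^{N+2}d^{N+2}$. So the ratio of the signature to the Euler number tends to $-2/(3N+3)$. We fix
$N$ so large that $\lim_d b_-(Q_d)/b_+(Q_d)<\rho$.

Let $d(l)$ be the least $d$ with $b_+(Q_d)\geq b_-(P_l)+11$. Since $b_+(Q_d)$ is a polynomial in $d$, the ratio
$b_+(Q_{d(l)})/b_-(P_l)$ tends to $1$. For large $l$ the surfaces $P=P_l$ and $Q=Q_{d(l)}$ therefore satisfy
$$
b_+(Q)-b_-(P)\geq11 \ , \qquad b_+(P)-b_-(Q)\geq1 \ , \qquad b_\pm(P)\geq2 \ .
$$
Let $S$ be the blowup of $P$ in $b_+(Q)-b_-(P)$ distinct points, with exceptional classes
$\epsilon_1,\epsilon_2,\ldots$, and let $S'$ be the blowup of $Q$ in $b_+(P)-b_-(Q)$ distinct points. Then
$b_\pm(S)=b_\mp(S')$, and both intersection forms are odd and indefinite. Hence there is an isomorphism $g$
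reversing their sign. As $v_1'+iv_2'$ is the class of a non-zero holomorphic two-form, $v_1'$ and $v_2'$ span a
positive definite plane, and so $v_1$ and $v_2$ span a negative definite one. We now modify $g$ by two
isometries of $H^2(S;\Z)$.

The class $v_1$ is a positive multiple of a primitive vector of negative square. This vector is orthogonal to
the image of an exceptional class of $S'$, so it is not characteristic. By the four squares theorem it has the
same square as some $\epsilon_1+a_2\epsilon_2+\ldots+a_5\epsilon_5$ with integers $a_j\geq0$. The latter vector
is primitive, and it is not characteristic because it is orthogonal to $\epsilon_6$. By Wall's theorem we may
assume that $v_1$ is a positive multiple of it. This gives~(ii), and makes $v_1$ algebraic.

Let $\Lambda\subset H^2(S;\Z)$ be the orthogonal complement of $\epsilon_1,\ldots,\epsilon_5$. The component of
$v_2$ in $\Lambda\otimes\Q$ is a rational multiple of a primitive vector $w\in\Lambda$. By Wall's theorem for
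$\Lambda$, it suffices to find a primitive algebraic vector in $\Lambda$ with the same square and type as $w$.
Let $A$ be an ample class on $P$, and $\mu$ a large integer. If $w$ is not characteristic, we take
$$
\mu A+\epsilon_6+a_7\epsilon_7+\ldots+a_{10}\epsilon_{10} \ ,
$$
which is orthogonal to $\epsilon_{11}$, and adjust its square by the four squares theorem. If $w$ is
characteristic, we start from the characteristic vector $c_1(P)+2\mu A+\sum_{j\geq6}\epsilon_j$. Its square
exceeds $w^2$ by a positive multiple of $8$. Every positive integer congruent to $3$ modulo $8$ is a sum of three
odd squares. So we reach the square $w^2$ by changing the coefficients of $\epsilon_7$, $\epsilon_8$ and
$\epsilon_9$ to other odd numbers. In both cases the vector is primitive, since $\epsilon_6$ has coefficient $1$.
\end{proof}

We fix these data for the rest of the paper. By Freedman's theorem $S$ and $S'$ are orientation-reversing
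homeomorphic. In particular they have the same Euler number and opposite signatures.

\subsection{Vector bundles}

The following consequence of standard facts about $K$-theory will produce holomorphic structures on the
projective side of our examples.

\begin{lem}\label{l:bundles}
Let $M$ be a simply connected smooth projective variety of dimension $d$, and let
$\rho_1,\ldots,\rho_r\in H^2(M;\Q)$ with $r\geq2d$. Suppose that all the power sums $\sum_j\rho_j^k$ are
algebraic. Then there is an integer $m>0$ such that the $m\rho_j$ are integral, and such that the direct sum
$F_m$ of the smooth line bundles with first Chern classes $m\rho_j$ is isomorphic to an algebraic vector bundle.
\end{lem}
\begin{proof}
Let $K^{alg}(M)$ be the Grothendieck group of algebraic vector bundles. The Chern character maps
$K^{alg}(M)\otimes\Q$ onto the algebraic classes, and $ch_k(F_m)=m^k\sum_j\rho_j^k/k!$. So for sufficiently
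divisible $m$ the Chern character of $F_m$ is that of an element of $K^{alg}(M)$. In topological $K$-theory the
two classes differ by a torsion element. If $l$ is the order of the torsion subgroup, then the Adams operation
$\psi^l$ strictly raises the skeletal filtration of torsion elements, so $\psi^{l^d}$ kills them. Adams
operations preserve the image of $K^{alg}(M)$, and $\psi^l[F_m]=[F_{lm}]$. After replacing $m$ by $l^dm$ we may
thus assume that $[F_m]$ comes from $K^{alg}(M)$.

Next we claim that every element of $K^{alg}(M)$ is congruent modulo $\Z$ to the class of a bundle of rank $2d$.
If $L$ is a globally generated line bundle, then $L^{-1}$ is a subbundle of a trivial bundle, so $-[L^{-1}]$ is
congruent to the class of a bundle. Every bundle $G$ is a quotient of a sum of copies of such an $L^{-1}$, so the
same holds for $-[G]$. Hence any given element is congruent to $[G_0]$ for a bundle $G_0$ of some rank
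$s\geq2d$. Choose $L$ so that $L$ and $G_0\otimes L$ are globally generated. By Serre's lemma, a globally
generated bundle of rank $>d$ has a nowhere vanishing section. Applying this repeatedly, we find bundles $G_1$
and $G_2$ of rank $d$ with
$$
[G_0\otimes L]=[G_1]+(s-d) \ , \qquad (s-d)[L]=[G_2]+(s-2d) \ .
$$
Then $[G_0]=[G_1\otimes L^{-1}]+[G_2^*]+(s-2d)$, which proves the claim.

It follows that $F_m$ is stably isomorphic to an algebraic bundle of rank $r$. As $r\geq d$, stably isomorphic
bundles of rank $r$ on $M$ are isomorphic.
\end{proof}

\section{Complex three-folds}

In~\cite{K08} the products of orientation-reversing homeomorphic surfaces with $\C P^1$ are shown to be
diffeomorphic using the h-cobordism theorem. We also have to treat branched coverings of these products, and so
we use the classification of six-manifolds instead. We view the first Pontryagin class of a closed oriented
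six-manifold as a linear form on $H^2$.

\begin{thm}[Wall~\cite{W66}, Jupp~\cite{J}, \v{Z}ubr~\cite{Z}]\label{t:WJZ}
Let $M$ and $M'$ be closed simply connected oriented smooth six-manifolds with torsion-free homology and the same
Euler number. Let $\gamma\colon H^2(M';\Z)\to H^2(M;\Z)$ be an isomorphism that preserves triple cup products,
$w_2$ and $p_1$. Then $\gamma$ is induced by an orientation-preserving diffeomorphism $M\to M'$.
\end{thm}

The homotopy version below is also due to \v{Z}ubr~\cite{Z}, see also~\cite{OV}. We recall how it follows,
because we need to control the induced map.

\begin{lem}\label{l:48}
If in Theorem~\ref{t:WJZ} the class $p_1$ is only preserved modulo $48$, then $\gamma$ is induced by an
orientation-preserving homotopy equivalence.
\end{lem}
\begin{proof}
The first Pontryagin class takes the value $48$ on a generator of $\pi_4(G/O)=\Z$. Since $\pi_5(G/O)=0$, this
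generator extends over the six-skeleton $S^4\cup e^6$ of $K(\Z,4)$. So every element of $48H^4(M;\Z)$ is the
Pontryagin class of a normal invariant of $M$. The surgery obstruction in $\Z_2$ can be removed, without changing
$p_1$, by a connected sum with the framed $S^3\times S^3$ of Kervaire invariant one. Surgery~\cite{Br} thus gives
an orientation-preserving homotopy equivalence $f_1\colon M_1\to M$ from a smooth manifold, with
$p_1(M_1)-f_1^*p_1(M)$ any prescribed multiple of $48$. We choose it so that $f_1^*\circ\gamma$ preserves $p_1$,
and apply Theorem~\ref{t:WJZ} to $M_1$ and $M'$.
\end{proof}

Let $x$ be the positive generator of $H^2(\C P^1;\Z)$, and define
$$
\gamma\colon H^2(S'\times\C P^1;\Z)\longrightarrow H^2(S\times\C P^1;\Z) \ , \qquad \gamma(a+tx)=g(a)-tx \ .
$$
The two changes of sign cancel, so $\gamma$ preserves triple products. It preserves $w_2$, because $g$ preserves
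characteristic vectors. It preserves $p_1$, because on either product this linear form vanishes on the
cohomology of the surface, and its value on $x$ is three times the signature. Hence $\gamma$ is induced by an
orientation-preserving diffeomorphism
\begin{equation}\label{eq:diffeo}
S\times\C P^1\longrightarrow S'\times\C P^1 \ .
\end{equation}

\begin{prop}\label{p:3folds}
There are simply connected smooth projective three-folds $Z$ and $Z'$, which are branched double coverings of
$S\times\C P^1$ and of $S'\times\C P^1$, with the following properties:
\begin{enumerate}
\item[(i)] Both covering maps induce isomorphisms on $H^2(-;\Z)$.
\item[(ii)] There is an orientation-preserving homotopy equivalence $Z\to Z'$ inducing $\gamma$.
\item[(iii)] One has $p_1(Z)=p_1(S)-3H^2-6kHx$ for an ample class $H$ on $S$ and an integer $k>0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $H$ be very ample on $S$, let $k>0$, and put $R=H+kx$ on $W=S\times\C P^1$. Let $Z\to W$ be the double
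covering branched along a general divisor $D\in|2R|$. This is a hypersurface in the total space of the line bundle
$R$, and is a general hyperplane section for a suitable projective embedding of that total space. By the
Lefschetz theorem for smooth quasi-projective varieties~\cite[Section~II.1.2]{GM}, the map $Z\to W$ induces
isomorphisms on $\pi_1$ and $H_2$. So $Z$ is simply connected, (i) holds, and the homology of $Z$ is
torsion-free by Poincar\'e duality. Triple products on $Z$ are twice those on $W$. The normal bundle of $Z$ in
the total space of $R$ is $2R$, which gives
\begin{equation}\label{eq:cover}
c_1(Z)=c_1(W)-R \ , \qquad p_1(Z)=p_1(W)-3R^2 \ .
\end{equation}
This proves (iii). The Euler number of $Z$ is $e(Z)=4c_2(S)-e(D)$, and the adjunction formula gives
$$
e(D)=c_2(W)D-c_1(W)D^2+D^3=ak-b \ ,
$$
where
$$
a=2c_2(S)-8c_1(S)H+24H^2 \ , \qquad b=8H^2-4c_1(S)H \ .
$$
Define $Z'$, $a'$ and $b'$ in the same way from $S'$, a very ample class $H'$ and an integer $k'>0$.

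Write $c=c_2(S)=c_2(S')$. Choose $H$ divisible by $96c$ and so large that $a>0$. Then choose $H'$ divisible by
$96ca$ and so large that $a'>0$. Now $a'\equiv2c \pmod a$, so $\gcd(a,a')$ divides $2c$, while $b-b'$ is
divisible by $96c$. Hence the equation $aj-a'j'=(b-b')/48$ has a solution in positive integers. With $k=48j$ and
$k'=48j'$ we get $e(Z)=e(Z')$.

The classes $R$ and $R'=H'+k'x$ are divisible by $48$. By~\eqref{eq:cover}, the map $\gamma$, viewed as a map
from $H^2(Z';\Z)$ to $H^2(Z;\Z)$, preserves triple products and $w_2$, and preserves $p_1$ modulo $48$. So (ii)
follows from Lemma~\ref{l:48}.
\end{proof}

\section{Higher dimensions}

In this section $(Z,Z')$ is either the pair from Proposition~\ref{p:3folds}, or the pair
$(S\times\C P^1,S'\times\C P^1)$. We denote by $f\colon Z\to Z'$ the homotopy equivalence from that proposition,
respectively the diffeomorphism~\eqref{eq:diffeo}. In both cases $f^*v_j'=v_j$, and the even rational cohomology
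of $Z$ is identified by pullback with $H^*(S\times\C P^1;\Q)$.

\subsection{Projective bundles}

Fix $n\geq18$ and put $r=n-6\geq12$. On $S\times K$ let $\ell_j=v_j+\alpha_j$ for $j=1,2$, and consider the $r$
rational classes
\begin{equation}\label{eq:roots}
\ell_1,\ -\ell_1,\ \ell_2,\ -\ell_2,\ \beta_0,\ \beta_0,\ -2\beta_0,\ \beta_1,\ -\beta_1,\ 0,\ \ldots,\ 0 \ .
\end{equation}
They all have type $(1,1)$. For a sufficiently divisible integer $m>0$, let $E$ be the direct sum of holomorphic
line bundles on $S\times K$ whose first Chern classes are $m$ times the classes~\eqref{eq:roots}. We pull $E$
back to $Z\times K$, and define
$$
X=\PP(E)\longrightarrow Z\times K \ .
$$
This is a simply connected compact K\"ahler manifold of dimension $7+(r-1)=n$.

\begin{prop}\label{p:model}
For a suitable $m$ there is an orientation-preserving homotopy equivalence from $X$ to a smooth projective
variety $X'$. If $Z=S\times\C P^1$, it can be taken to be a diffeomorphism.
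\end{prop}
\begin{proof}
On the projective six-fold $S'\times K'$ consider the list~\eqref{eq:roots} with $\ell_j$ replaced by
$\ell_j'=v_j'+\alpha_j$. The classes $\ell_j'$ do not have type $(1,1)$. Nevertheless we claim that all power sums
of this list are algebraic.

The $\beta_j$ are algebraic on $K'$, so it suffices to treat $\ell_1'^2+\ell_2'^2$ and $\ell_1'^2\ell_2'^2$. Put
$u=\ell_1'+i\ell_2'=q^*\alpha+\alpha$. Each of the two summands has square zero, so $u^3=0$. Since
$\ell_1'\ell_2'=(u^2-\bar u^2)/4i$, we get
$$
\ell_1'^2+\ell_2'^2=u\bar u \ , \qquad \ell_1'^2\ell_2'^2=\tfrac18(u\bar u)^2 \ .
$$
It remains to see that $u\bar u$ is algebraic. It is pulled back from a class on $K_0\times K'$, which
corresponds to the class
\begin{equation}\label{eq:class}
(dz_1\wedge dz_2+dz_1'\wedge dz_2')\wedge(d\bar z_1\wedge d\bar z_2+d\bar z_1'\wedge d\bar z_2')
\end{equation}
on the Abelian variety $(T,I)\times(T,I)\times(T,-I)$. Here $z$ and $z'$ are the standard coordinates on the first
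two factors. Up to sign, each of the four terms of~\eqref{eq:class} is a product of two of the forms
$dz_j\wedge d\bar z_j$, $dz_j\wedge d\bar z_j'$, $dz_j'\wedge d\bar z_j$ and $dz_j'\wedge d\bar z_j'$. The real
and imaginary parts of these forms are divisor classes, so the real class~\eqref{eq:class} is algebraic. Pulling
it back to the product of the blown-up tori, and pushing it forward by the quotient map of degree four, we see
that the class on $K_0\times K'$ is algebraic. This proves the claim.

As $r\geq12$, Lemma~\ref{l:bundles} gives an integer $m$ and an algebraic bundle $E'$ of rank $r$ on
$S'\times K'$ that is smoothly isomorphic to the sum of line bundles defined by $m$ times our list. We use this
$m$ in the definition of $E$. Pull $E'$ back to $Z'\times K'$ and let $X'=\PP(E')$, a smooth projective variety.

Let $h$ be the diffeomorphism~\eqref{eq:h}. Then $(f\times h)^*$ takes $\ell_j'$ to $\ell_j$ and $\beta_j$ to
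$\beta_j$. Therefore $(f\times h)^*E'$ and $E$ are isomorphic as complex vector bundles. The induced bundle map
$X\to X'$ is an orientation-preserving homotopy equivalence, and it is a diffeomorphism if $f$ is one.
\end{proof}

Let $y\in H^2(X;\Z)$ be the first Chern class of $\OO(1)$. The cohomology of $X$ is a free module over that of
$Z\times K$, with basis $1,y,\ldots,y^{r-1}$. Since $c_1(E)=0$, the relation for $y$ reads
\begin{equation}\label{eq:rel}
y^r+c_2(E)y^{r-2}+\ldots+c_r(E)=0 \ .
\end{equation}
The vertical tangent bundle is stably isomorphic to $E\otimes\OO(1)$, so in rational cohomology
\begin{equation}\label{eq:charX}
\begin{split}
c_1(X)&=c_1(Z)+c_1(K)+ry \ ,\\
p_1(X)&=p_1(Z)+p_1(K)+ry^2-2c_2(E) \ .
\end{split}
\end{equation}

\subsection{Hodge structures}

Let $Y$ be any compact K\"ahler manifold, together with an isomorphism of graded rings
$H^*(Y;\Q)\cong H^*(X;\Q)$. We use it to transfer the Hodge structure of $Y$ to $H^*(X;\Q)$. Throughout this
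subsection, Hodge classes and Hodge types refer to this structure.

The circle acts on $H^*(X;\R)$ by ring automorphisms, with $z$ acting on $H^{p,q}$ by $z^{p-q}$. A rational
subspace is a Hodge substructure if and only if it is invariant, and a rational class is a Hodge class if and only
if it is fixed. Since the circle is connected, it preserves every irreducible component of an invariant algebraic
subset of $H^2(X;\C)$. This is Deligne's lemma, see~\cite[Section~3.1]{V1}. The argument for the Chern classes
below follows~\cite{V3}.

\begin{lem}\label{l:kunneth}
The classes $x$, $y$ and $c_j(E)$ are Hodge classes. The subspace $\ext^2U$ and all the K\"unneth summands
$H^a(S;\Q)\otimes H^b(\C P^1;\Q)\otimes H^c(K;\Q)$ are Hodge substructures.
\end{lem}
\begin{proof}
The set $\{a\in H^2(X;\C)\mid a^8=0\}$ contains the hyperplane $H^2(Z\times K;\C)$, and it does not contain a
K\"ahler class of $Y$. So this hyperplane is one of its irreducible components, and is invariant. The subalgebra
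generated by it, which is the cohomology of $S\times\C P^1\times K$, is then invariant too.

The circle acts trivially on every one-dimensional real representation. Hence $z\cdot y=y+b$ for some
$b\in H^2(Z\times K;\R)$. Apply $z$ to~\eqref{eq:rel} and subtract~\eqref{eq:rel}. The result is a relation of
degree less than $r$ in $y$, so all its coefficients vanish. The coefficient of $y^{r-1}$ is $rb$, whence $b=0$.
The other coefficients then give $z\cdot c_j(E)=c_j(E)$.

Next we determine the classes $a\in H^2(Z\times K;\C)$ with $a^2=0$. By the K\"unneth formula such a class comes
from one of the two factors. For $a=a_0+tx$ with $a_0\in H^2(S;\C)$ we have $a^2=a_0^2+2ta_0x$. For
$a=a_0+\sum t_j\Delta_j$ with $a_0\in\ext^2U_\C$ we have $a^2=a_0^2+\sum t_j^2\Delta_j^2$. So the set of these
classes has three irreducible components: the line $\C x$, the quadric cone in $H^2(S;\C)$, and the cone of
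decomposable elements in $\ext^2U_\C$. Their spans are invariant. The annihilator of $\ext^2U$ in
$H^2(Z\times K;\Q)$ is the span of the $\Delta_j$, which is therefore invariant as well. Thus $H^2(S)$,
$H^2(\C P^1)$ and $H^2(K)$ are invariant. They generate the rational cohomology rings of the three factors, and
the lemma follows.
\end{proof}

\begin{lem}\label{l:weight1}
The Hodge structure on $\ext^2U=H^2(T\times T;\Q)$ is the one defined by some constant complex structure on
$T\times T$.
\end{lem}
\begin{proof}
Let $\theta$ be the infinitesimal generator of the circle action. It is a real derivation, and acts on $H^{p,q}$
by $i(p-q)$. We saw that the circle preserves the cone of decomposable elements in $\ext^2U_\C$. This is the cone
over the Grassmannian of two-planes in $U_\C\cong\C^8$, whose automorphism group is $PGL(U_\C)$ by a theorem of
Chow~\cite{Ch}. So on $\ext^2U_\C$ the derivation $\theta$ is induced by an endomorphism $\theta_0$ of $U_\C$.
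The representation of $\mathfrak{gl}(U_\C)$ on $\ext^2U_\C$ is faithful. It follows that $\theta_0$ is unique,
real and semisimple.

Its eigenvalues $d_1,\ldots,d_8$ satisfy $d_j+d_k\in\{0,\pm2i\}$ for $j\neq k$. From the identity
$2d_j=(d_j+d_k)+(d_j+d_l)-(d_k+d_l)$ we see that $d_j=in_j$ with integers $n_j$, and these all have the same
parity. As $\theta_0$ is real, the non-zero $n_j$ come in pairs of opposite sign. If $n_j=-n_k\neq0$, then
$|n_j|+|n_l|\leq2$ for all $l\neq j,k$. Therefore either all $n_j$ are $\pm1$, or at most two of them are non-zero.

In the second case we exclude the situation as in~\cite[Section~3.2]{V1}. Choose independent real vectors $u_1$,
$u_2$, $u_3$ in the kernel of $\theta_0$. Then $u_1\wedge u_2$ and $u_1\wedge u_3$ span a plane of real
$(1,1)$-classes on which all products vanish. This contradicts the Hodge index theorem on $Y$. So
$\theta_0^2=-1$, and the transpose of $\theta_0$ is the required complex structure.
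\end{proof}

\begin{prop}\label{p:obstruction}
If $H^2(S;\Q)$ contains a Hodge class $w$ whose intersection number with $v_1$ on $S$ is non-zero, then $Y$ is not
projective.
\end{prop}
\begin{proof}
By Lemma~\ref{l:kunneth} the power sums of the classes~\eqref{eq:roots} are fixed by the circle, and so are their
K\"unneth components. The second power sum is $2(\ell_1^2+\ell_2^2+3\beta_0^2+\beta_1^2)$, and the third is
$-6\beta_0^3$. Hence the three classes
$$
\xi=v_1\otimes\alpha_1+v_2\otimes\alpha_2 \ , \qquad \eta=\alpha_1^2+\alpha_2^2+3\beta_0^2+\beta_1^2 \ , \qquad
\beta_0^3
$$
are fixed.

The span $V$ of $v_1$ and $v_2$ is the smallest subspace of $H^2(S;\R)$ with $\xi\in V\otimes H^2(K;\R)$, so it
is invariant. The circle acts trivially on the line $H^4(S;\R)$, and thus preserves the intersection form of $S$.
This form is definite on $V$, so the circle acts on $V$ by rotations. The orthogonal projection of $w$ to $V$ is
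non-zero and fixed. Therefore the action on $V$ is trivial. As $\xi$ is fixed, $\alpha_1$ and $\alpha_2$ are fixed.

For a non-degenerate two-form $\beta$ in eight variables, multiplication by $\beta$ and multiplication by
$\beta^2$ are injective on $\ext^2U_\R$. So $0=\theta(\beta_0^3)=3\beta_0^2\,\theta(\beta_0)$ shows that $\beta_0$
is fixed. Then $0=\theta(\eta)=2\beta_1\theta(\beta_1)$ shows that $\beta_1$ is fixed.

We conclude that $\alpha_1$, $\alpha_2$, $\beta_0$ and $\beta_1$ have type $(1,1)$ for the complex structure of
Lemma~\ref{l:weight1}. By Lemma~\ref{l:rigid}, the Hodge structure $H^2(Y;\Q)$ contains $H^2(T;\Q)$, with the
Hodge structure of $J$ or of $-J$, as a substructure. If $Y$ were projective, then $H^2(Y;\Q)$ and all its
substructures would be polarisable. This is impossible by Lemma~\ref{l:nonpol}.
\end{proof}

\subsection{Homeomorphism and deformation types}

We can now answer the question of Schreieder and Tasin.

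\begin{thm}\label{t:main}
For every $n\geq18$ there is a simply connected compact K\"ahler manifold of complex dimension $n$ that is
orientation-preserving homotopy equivalent to a smooth complex projective variety, but is not homeomorphic to any
smooth complex projective variety.
\end{thm}
\begin{proof}
Construct $X$ from the double covering $Z$ of Proposition~\ref{p:3folds}. By Proposition~\ref{p:model} it has the
oriented homotopy type of a projective variety.

Let $Y$ be a K\"ahler manifold homeomorphic to $X$, with no condition on orientations. By Novikov's
theorem~\cite{N} the homeomorphism identifies the rational classes $p_1(X)$ and $p_1(Y)=c_1^2(Y)-2c_2(Y)$. So
$p_1(X)$ is a Hodge class for $Y$. By~\eqref{eq:charX} and Lemma~\ref{l:kunneth}, the same is true for
$p_1(Z)+p_1(K)$, and for each of its K\"unneth components. By Proposition~\ref{p:3folds}, the component in
$H^2(S)\otimes H^2(\C P^1)$ is $-6kHx$. Since $x$ is a Hodge class and multiplication by $x$ is injective on
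$H^2(S)$, the class $H$ is a Hodge class for $Y$. It is ample on $S$, so $H\cdot v_1\neq0$ by
Proposition~\ref{p:surfaces}. Proposition~\ref{p:obstruction} shows that $Y$ is not projective.
\end{proof}

Without the branched covering, the first Chern class takes over the role of the Pontryagin class.

\begin{thm}\label{t:diff}
For every $n\geq18$ there is a simply connected compact K\"ahler manifold $X$ of complex dimension $n$ with the
following properties:
\begin{enumerate}
\item[(i)] $X$ is orientation-preserving diffeomorphic to a smooth complex projective variety.
\item[(ii)] There is no smooth complex projective variety $Y$ with an isomorphism of graded rings
$H^*(Y;\Q)\cong H^*(X;\Q)$ that takes $c_1(Y)$ to $c_1(X)$.
\end{enumerate}
In particular, the almost complex structure of $X$ is not homotopic to that of a projective structure, and $X$ is
not deformation equivalent to a projective variety.
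\end{thm}
\begin{proof}
Construct $X$ from $Z=S\times\C P^1$. Then (i) is contained in Proposition~\ref{p:model}. If $Y$ is a K\"ahler
manifold with an isomorphism as in (ii), then $c_1(X)$ is a Hodge class for $Y$. By~\eqref{eq:charX} and
Lemma~\ref{l:kunneth}, so is its component $c_1(S)\in H^2(S;\Q)$. As $c_1(S)\cdot v_1\neq0$,
Proposition~\ref{p:obstruction} shows that $Y$ is not projective. The last assertion follows because homotopies of
almost complex structures and deformations preserve the first Chern class.
\end{proof}

\begin{rem}
The hypothesis of Proposition~\ref{p:obstruction} fails for the projective variety $X'$, as it must. For its
Hodge structure $v_1+iv_2$ and $\alpha_1+i\alpha_2$ have type $(2,0)$. The circle rotates both planes at the same
speed, which leaves $\xi$ fixed, and every Hodge class in $H^2(S;\Q)$ is orthogonal to $v_1$.
\end{rem}

The bound $n\geq18$ comes from the rank $12$ in Lemma~\ref{l:bundles}, and there is no reason to expect it to be
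sharp. By~\cite{Kod,Lin} there are no examples in dimensions $\leq3$.

\begin{prob}
Do Theorems~\ref{t:main} and~\ref{t:diff} hold for $4\leq n\leq17$?
\end{prob}

One case lies between our two theorems. The obstruction in Theorem~\ref{t:main} is invariant under
homeomorphisms, and so cannot detect it.

\begin{prob}
Is there a compact K\"ahler manifold that is homeomorphic to a smooth complex projective variety, but is not
diffeomorphic to any?
\end{prob}

\end{document}
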